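\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\er{\mathbb R}
\def\zet{\mathbb Z}
\def\D{\mathcal D}
\def\E{\mathcal E}
\def\K{\mathcal K}
\def\T{\mathcal T}
\def\phi{\varphi}
\def\epsilon{\varepsilon}
\def\id{\operatorname{id}}
\def\loc{\operatorname{loc}}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\inte{\operatorname{int}}
\def\TO{\mathrm{TOP}/\mathrm{O}}
\def\PO{\mathrm{PL}/\mathrm{O}}
\newcommand{\step}[2]{\par\medskip\noindent{\bf Step #1. #2.} }

\begin{document}

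\title[Diffeomorphic approximation in higher dimensions]{Diffeomorphic approximation of piecewise affine and quasiconformal homeomorphisms in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a locally quasiconformal homeomorphism between domains in $\er^d$, $d\neq 4$. We show that $f$ can be approximated by diffeomorphisms in Sobolev norms, together with its inverse, if and only if it is isotopic to a diffeomorphism. The bi-Lipschitz constant and the dilatation of the approximations are controlled by those of $f$. For locally finite piecewise affine homeomorphisms, approximation is possible on every domain if $d\le 7$, and on contractible domains in every dimension. For each $d\ge 9$ it can fail.
\end{abstract}

\maketitle

\section{Introduction}

The Ball--Evans problem asks whether a Sobolev homeomorphism is a strong limit of diffeomorphisms. A natural attack is to produce a piecewise affine or bi-Lipschitz approximation first and to smooth it afterwards. Whether piecewise affine homeomorphisms can be smoothed in dimension $d\geq3$ is \cite[Open Problem 2]{Hencl}. Campbell, D'Onofrio and V\'itek \cite[Theorem A]{CDV} showed that they can for $d=3,4$. For a locally finite piecewise affine homeomorphism $f:\Omega\to\Delta$, exponents $p,q\in[1,\infty)$ and $\epsilon>0$, they find a diffeomorphism $g:\Omega\to\Delta$ with
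\begin{equation}\label{approx}
\begin{aligned}
\|g-f\|_{L^\infty(\Omega)}&+\|g^{-1}-f^{-1}\|_{L^\infty(\Delta)}\\
&+\|Dg-Df\|_{L^p(\Omega)}+\|Dg^{-1}-Df^{-1}\|_{L^q(\Delta)}<\epsilon .
\end{aligned}
\end{equation}

In this paper we determine exactly when \eqref{approx} can be achieved in the other dimensions. We do so for all locally quasiconformal maps, a class which contains the locally bi-Lipschitz and the locally finite piecewise affine homeomorphisms. The only obstruction is topological.

\begin{thmx}\label{General}
Let $d\ge2$, $d\neq4$, and $p,q\in[1,\infty)$. Let $f:\Omega\to\Delta$ be a locally quasiconformal homeomorphism between domains in $\er^d$ with $Df\in L^p_{\loc}(\Omega)$ and $Df^{-1}\in L^q_{\loc}(\Delta)$. The following are equivalent.
\begin{enumerate}[\upshape(i)]
\item For every $\epsilon>0$ there is a $\mathcal C^\infty$-diffeomorphism $g:\Omega\to\Delta$ satisfying \eqref{approx}.
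\item $f$ is a locally uniform limit of smooth embeddings $\Omega\to\er^d$.
\item $f$ is isotopic, through homeomorphisms of $\Omega$ onto $\Delta$, to a diffeomorphism.
\end{enumerate}
They hold if $d\le3$, if $\Omega$ is contractible, or if $5\le d\le 7$ and $H^3(\Omega;\zet/2)=0$.

Suppose that they hold. If $f$ is $K$-quasiconformal, then $g$ in {\upshape(i)} can be taken $K'(d,K)$-quasiconformal. If $|Df|,|Df^{-1}|\le L$ almost everywhere, then $g$ can be taken with $|Dg|,|Dg^{-1}|\le L'(d,L)$.
\end{thmx}

For piecewise affine maps the obstruction vanishes in a larger range.

\begin{thmx}\label{PL}
Let $f:\Omega\to\Delta$ be a locally finite piecewise affine homeomorphism between domains in $\er^d$, $d\geq 2$, and let $p,q\in[1,\infty)$. Assume one of the following:
\begin{enumerate}[\upshape(a)]
\item $d\le7$;
\item $d=8$ and $H^1(\Omega;\zet/2)=0$;
\item $H^k(\Omega;\Gamma)=0$ for all $k\ge7$ and all finite abelian groups $\Gamma$ (for instance, $\Omega$ is contractible).
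\end{enumerate}
Then for every $\epsilon>0$ there is a $\mathcal C^\infty$-diffeomorphism $g:\Omega\to\Delta$ satisfying \eqref{approx}.
\end{thmx}

Some restriction is necessary in both theorems.

\begin{thmx}\label{Counter}
\begin{enumerate}[\upshape(a)]
\item For every $d\ge9$ there is a bi-Lipschitz, locally finite piecewise affine homeomorphism $f$ between two bounded domains in $\er^d$ which are not diffeomorphic.
\item For every $d\ge5$ there is a bi-Lipschitz homeomorphism $f$ between bounded domains in $\er^d$ which is not isotopic to a diffeomorphism.
\end{enumerate}
In both cases $f$ is not a limit of smooth embeddings into $\er^d$, either locally uniformly or in $W^{1,p}_{\loc}$ for any $p>d-1$.
\end{thmx}

Thus the theorem of \cite{CDV} holds as stated for $d\le7$ and is false for $d\ge9$. We do not decide it for those domains in $\er^8$ that satisfy neither (b) nor (c) of Theorem~\ref{PL}. There Theorem~\ref{General} reduces it to a question of pure topology. Theorem~\ref{Counter} also answers \cite[Open Problem 3]{Hencl} for $d\geq5$: that problem asks for a counterexample to the Ball--Evans problem with $p\ge[d/2]$, the examples of \cite{CHT} having $p<[d/2]$.

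Let us recall the earlier work. The planar Ball--Evans problem was solved in \cite{IKO,HP}. In the plane, approximation of a map together with its inverse was obtained for piecewise affine maps in \cite{MP}, and for bi-Lipschitz maps, with control of the constant, in \cite{DP}. The recent preprints \cite{OA} solve the Ball--Evans problem for $d=3$, without convergence of the inverses, and include a smoothing of locally bi-Lipschitz maps in that dimension. For $d\ge5$ the closest Sobolev result that we know is \cite{CS}, where piecewise affine homeomorphisms are approximated by smooth homeomorphisms whose inverses need not be smooth. Our contribution concerns $d\geq5$. We include $d\le3$ because the proof is the same, and the case $d=4$ of Theorem~\ref{PL} is quoted from \cite{CDV}.

The topology that we use is classical. Obstructions to smoothing go back to Munkres \cite{Munk}, and we rely on the theory of Hirsch--Mazur \cite{HM} and Kirby--Siebenmann \cite{KS}. For compactly supported homeomorphisms the equivalence of (ii) and (iii) is due to M\"uller \cite{Muller}. Quasiconformal maps of closed manifolds without piecewise linear approximations appear in \cite{McM}.

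These theories give no bound on derivatives, and obtaining one is our main task. The construction in \cite{CDV} needs the group of sense-preserving diffeomorphisms of $S^{d-1}$ to be connected. We need only that a local smoothing problem has \emph{finitely many} solutions up to concordance. A global smoothing tells us which class to use in each cube of a grid, and we replace it there by a representative from a compact family. Working colour by colour with finitely many models is an idea of Carleson \cite{Carleson}, developed by Tukia and V\"ais\"al\"a \cite{TV} and used by Kiikka \cite{Kiikka} for uniform approximation by quasiconformal diffeomorphisms when $d\le3$. Finite homotopy groups play a similar role in the quantitative topology of Ferry and Weinberger \cite{FW}.

Section~\ref{Prelim} collects the results that we quote. Section~\ref{Construction} contains the construction and the proof of Theorem~\ref{General}. Theorems~\ref{PL} and~\ref{Counter} are proved in Section~\ref{Higher}.

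\section{Preliminaries}\label{Prelim}

Smooth means $\mathcal C^\infty$, and ``near a set'' means on a neighbourhood of it. We write $|S|$ for Lebesgue measure and $|T|$ for the operator norm. For a ball or a cube $Q$, the set $tQ$ is its concentric dilate. Cubes are closed, with centre $c_Q$ and side $\ell(Q)$. A locally finite piecewise affine homeomorphism is one which is affine on each simplex of a locally finite triangulation of its domain.

A homeomorphism $f\in W^{1,d}_{\loc}$ is \emph{$K$-quasiconformal} if $Df$ is invertible and $|Df|\,|(Df)^{-1}|\le K$ almost everywhere. It is \emph{locally quasiconformal} if it is quasiconformal on each relatively compact subdomain. Then $f^{-1}$ is also locally quasiconformal, and both maps are differentiable almost everywhere, preserve null sets and satisfy the change of variables formula \cite{Vaisala}. If $f$ is $K$-quasiconformal on a ball $2B$, then it is quasisymmetric on $B$:
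\begin{equation}\label{qs}
\frac{|f(x)-f(y)|}{|f(x)-f(z)|}\le\omega_K\Big(\frac{|x-y|}{|x-z|}\Big)\qquad\text{for distinct }x,y,z\in B .
\end{equation}
Here $\omega_K$ is a homeomorphism of $[0,\infty)$ depending only on $d$ and $K$, see \cite[Chapter 11]{Heinonen}. Consequently such maps, once normalized, are equicontinuous on $B$ and their limits are embeddings.

\subsection{Spaces of embeddings}
For open sets $U,G\subset\er^d$ let $\E(U,G)$ be the space of topological embeddings $U\to\er^d$ which are local diffeomorphisms on $G\cap U$. Convergence means locally uniform convergence on $U$ together with $\mathcal C^\infty_{\loc}$ convergence on $G\cap U$. This topology is metrizable.

Relative compactness in $\E(U,G)$ is a local property: it suffices to check it for the restrictions to a neighbourhood of each point of $U$. Indeed, a diagonal argument then gives a subsequence with a locally injective limit. If the limit took the same value at two points, then by degree theory the approximating embeddings would take that value near both points, which is impossible.

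We use the deformation theorem of Edwards and Kirby \cite[Theorem 5.1]{EK} in the following form; see also \cite{Sieb}.

\begin{thm}\label{EK}
Let $U\subset\er^d$ be open, let $F\subset U$ be compact, and let $C',C''\subset\er^d$ be compact, possibly empty, with $C'\subset\inte C''$. There is a compact set $F'\subset U$ with the following property. To every embedding $u:U\to\er^d$ which is the identity on $C''\cap U$ and is close enough to the inclusion, one can assign a homeomorphism $e(u)$ of $U$, continuously in $u$, so that
$$u\circ e(u)=\id\ \text{ on }F,\qquad e(\id)=\id,$$
and $e(u)$ is isotopic to the identity through homeomorphisms fixing $C'\cap U$ and $U\setminus F'$ pointwise.
\end{thm}

If $u_t$ is the deformation of $u=u_0$ given in \cite{EK}, the isotopy is $u^{-1}\circ u_t$.

\subsection{Smooth structures}
An embedding $h$ of an open set $U\subset\er^d$ into $\er^d$ pulls the standard smooth structure back to a structure $\Sigma_h$ on $U$. Let $C$ be closed in $U$. Two smooth structures which agree near $C$ are \emph{concordant rel $C$} if they are the two ends of a smooth structure on $U\times[0,1]$ that is a product near $C\times[0,1]$. This is an equivalence relation. If $e$ is isotopic to the identity through homeomorphisms fixing a neighbourhood of $C$, then $\Sigma_{h\circ e}$ and $\Sigma_h$ are concordant rel $C$.

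\begin{definition}
Let $d\neq4$. We call $h$ \emph{smoothable rel $C$} if it is a local diffeomorphism near $C$ and, in the case $d\ge5$, the structure $\Sigma_h$ is concordant rel $C$ to the standard one. If $C=\emptyset$ we just say \emph{smoothable}.
\end{definition}

\begin{thm}\label{KS}
Let $d\ne4$, let $U\subset\er^d$ be open and let $C$ be closed in $U$.
\begin{enumerate}[\upshape(a)]
\item Let $h$ be smoothable rel $C$, let $D$ be closed in $U$ and let $V\supset D$ be open. There is a homeomorphism $\phi$ of $U$, isotopic to the identity and equal to it near $C\cup(U\setminus V)$, such that $h\circ\phi$ is smoothable rel $C\cup D$.
\item Let $d\ge5$ and fix a smooth structure $\Sigma$ on $U$. The concordance classes rel $C$ of structures equal to $\Sigma$ near $C$ correspond bijectively to the homotopy classes rel $C$ of maps $U\to\TO$ equal to the base point near $C$. The class of $\Sigma$ corresponds to the constant map. The correspondence is compatible with restriction to open sets, with shrinking $C$, and with products with $\er^k$.
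\item All the groups $\pi_k(\TO)$ are finite. For $k\le6$ they vanish, except that $\pi_3(\TO)=\zet/2$.
\end{enumerate}
\end{thm}

For $d\ge5$, part (a) is the local form of ``concordance implies isotopy'' \cite[Essay I, Theorem 4.1]{KS}. For $d\le3$ it is the relative form of the uniqueness of smooth structures, due to Moise and Munkres \cite{Moise,Munk}; see also \cite{Hatcher} for $d=2$. Parts (b) and (c) are in \cite[Essay IV, \S10 and Essay V, \S5]{KS}.

\begin{lemma}\label{Top}
Let $d\ne4$ and let $f:\Omega\to\Delta$ be a homeomorphism between domains in $\er^d$.
\begin{enumerate}[\upshape(a)]
\item If $f$ is a locally uniform limit of smooth embeddings, then $f$ is smoothable.
\item Let $C\subset\Omega$ be a locally finite union of disjoint closed balls. If $f$ is smoothable and is a local diffeomorphism near $C$, then $f$ is smoothable rel $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
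We may assume $d\ge5$. Let $\kappa:\Omega\to\TO$ classify $\Sigma_f$ with respect to the standard structure.

(a) Exhaust $\Omega$ by compact polyhedra $P_n\subset\inte P_{n+1}$. Fix $n$ and take a smooth embedding $g$ very close to $f$ near $P_{n+1}$. Theorem~\ref{EK}, applied to $f^{-1}\circ g$, gives a small homeomorphism $e$ of $\Omega$, isotopic to the identity, with $f\circ e^{-1}=g$ near $P_n$. Hence $\kappa$ is null-homotopic on each $P_n$. The remaining obstruction lies in $\varprojlim^1$ of the fundamental groups of the spaces of maps $P_n\to\TO$. These groups are finite, so it vanishes.

(b) Take $\kappa$ constant on slightly larger disjoint balls. On each of them a null-homotopy of $\kappa$ defines an element of $\pi_1(\TO)=0$. So the null-homotopy can be deformed to one which is constant on these balls.
\end{proof}

\section{The construction}\label{Construction}

Throughout this section $d\ne4$. We begin with the local statement which supplies all our bounds. Put
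$$Q_0=[-\tfrac12,\tfrac12]^d,\qquad U=\inte4Q_0,\qquad U'=\inte\tfrac72Q_0,\qquad V=\inte3Q_0,$$
and write $\E(G)=\E(U,G)$. Fix a cube $D\subset V$, a finite union of cubes $C$, and an open set $G\supset C$. Let
$$G^*=\inte(C\cup D),\qquad Z=U\cap\big(C\cup D\cup(U\setminus V)\big).$$

A \emph{solution} for $h\in\E(G)$ is a homeomorphism $\phi$ of $U$, equal to the identity near $(C\cap U)\cup(U\setminus V)$, such that $h\circ\phi$ is a local diffeomorphism near $(C\cup D)\cap U$. For any two solutions, $\Sigma_{h\circ\phi}$ and $\Sigma_{h\circ\phi'}$ agree near $Z$. We call $\phi$ and $\phi'$ \emph{equivalent} if these structures are concordant rel $Z$. For $d\le3$ we declare all solutions equivalent.

\begin{lemma}\label{Local}
For every compact set $\K\subset\E(G)$ there is a compact set $\K^*\subset\E(G^*)$ with the following property. For each $h\in\K$ there is a homeomorphism $e$ of $U$ such that
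\begin{enumerate}[\upshape(1)]
\item $e$ is isotopic to the identity through homeomorphisms fixing a neighbourhood of $(C\cap U)\cup(U\setminus U')$;
\item every solution for $h\circ e$ is equivalent to a solution $\phi$ with $h\circ e\circ\phi\in\K^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{1}{Reduction to a model}
Fix $m\in\K$. Choose compact sets $C',C''$ with
$$C\cap\overline{U'}\subset\inte C',\qquad C'\subset\inte C'',\qquad C''\subset G\cap U,$$
and choose $\chi\in\mathcal C_c^\infty(m(G\cap U))$ equal to $1$ on $m(C'')$. For $h\in\E(G)$ put
$$\psi_h=\id+\chi\cdot(h\circ m^{-1}-\id).$$
This map depends continuously on $h$ in $\mathcal C^\infty(\er^d,\er^d)$, and $\psi_m=\id$. So for $h$ close to $m$ it is a diffeomorphism of $\er^d$, and $\psi_h\circ m=h$ on $C''$.

For such $h$ the embedding $u_h=m^{-1}\circ\psi_h^{-1}\circ h$ is defined on $U'$ and is the identity on $C''\cap U'$. It depends continuously on $h$, and $u_m=\id$. Apply Theorem~\ref{EK} on $U'$ with $F=\overline V$, and extend $e_h=e(u_h)$ by the identity to $U$. Then $e_h$ satisfies (1), depends continuously on $h$, and
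\begin{equation}\label{model}
h\circ e_h=\psi_h\circ m\quad\text{on }\overline V .
\end{equation}

\step{2}{Finitely many classes}
Since $\psi_h$ is a diffeomorphism, \eqref{model} shows that $h\circ e_h$ and $m$ have the same solutions, and that $\Sigma_{h\circ e_h\circ\phi}=\Sigma_{m\circ\phi}$ on $V$ for each solution $\phi$. A concordance rel $Z$ is a product outside a compact subset of $V$. So the two equivalence relations also coincide.

For $d\ge5$, Theorem~\ref{KS}(b) embeds the set of classes in the set of based homotopy classes of maps $U/Z\to\TO$. The space $U/Z$ is a finite complex, so this set is finite by Theorem~\ref{KS}(c). Thus in every dimension there is a finite set $S_m$, possibly empty, containing one solution for $m$ from each class.

\step{3}{Compactness}
For $\phi\in S_m$, the map $h\mapsto h\circ e_h\circ\phi$ is continuous into $\E(G^*)$. Continuity for locally uniform convergence is clear. On $G^*\cap V$ the composition equals $\psi_h\circ(m\circ\phi)$, where $m\circ\phi$ is a fixed local diffeomorphism. The rest of $G^*\cap U$ lies in $\inte C$, where the composition equals $h$.

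Cover $\K$ by finitely many compact relative neighbourhoods of points $m$ on which Step 1 applies. Let $\K^*$ be the union of their images under the finitely many maps just described.
\end{proof}

Next we fix the data for the global construction. Two dyadic cubes $Q,Q'$ are \emph{neighbours} if $4Q\cap4Q'\ne\emptyset$. Choose $N=N(d)$ greater than the number of neighbours $Q'$ of a dyadic cube $Q$ that satisfy $\frac12\le\ell(Q')/\ell(Q)\le2$, and put $M=100\,d\,2^N$.

For each integer $n\ge10$ apply Theorem~\ref{EK} on the ball $B(0,1-\frac1n)$, with $F=\overline{B(0,1-\frac2n)}$ and $C'=C''=\emptyset$. Call the resulting homeomorphism $e_n(u)$ and extend it by the identity. Fix $0<\theta(n)\le(100Mn^2)^{-1}$ so small that $e_n(u)$ is defined, and $|e_n(u)-\id|\le n^{-2}$, for every embedding $u$ with $|u-\id|\le\theta(n)$ on $B(0,2)$.

Let $f:\Omega\to\Delta$ be locally quasiconformal and put $\delta(x)=\min\{1,\dist(x,\partial\Omega)\}$. Let $K(x)$ be the least integer for which $f$ is $K(x)$-quasiconformal on $B(x,\delta(x)/2)$, and set
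$$K^*(x)=\sup\{K(y):|y-x|\le\delta(x)/10\}.$$
This function is locally bounded.

Let $\rho_0$ be a positive $1$-Lipschitz function on $\Omega$ with $\rho_0\le\delta/100$. Consider a locally finite family of balls $B_i=B(x_i,r_i)$ with disjoint closures in $\Omega$, together with integers $n_i\ge10$, and write $\eta_i=1/n_i$. We call the family \emph{admissible} if, for each $i$,
\begin{itemize}
\item $r_i\le\rho_0$ on $B_i$;
\item $f$ is differentiable at $x_i$, and $A_i(x)=f(x_i)+Df(x_i)(x-x_i)$ is invertible;
\item the map $u_i(y)=r_i^{-1}\big(A_i^{-1}(f(x_i+r_iy))-x_i\big)$ satisfies $|u_i-\id|\le\theta(n_i)$ on $B(0,2)$.
\end{itemize}
Given such a family, define the positive $1$-Lipschitz function
$$\rho(x)=\min\Big\{\rho_0(x),\ \inf_i\big[\eta_ir_i+\dist(x,(1-\eta_i)B_i)\big]\Big\}.$$
Let $\D$ be the set of maximal dyadic cubes $Q\subset\Omega$ with $M\ell(Q)\le\min_Q\rho$. These cubes tile $\Omega$ locally finitely, and
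$$M\ell(Q)\le\rho\le3M\ell(Q)\quad\text{on }Q .$$
Hence the sides of neighbours in $\D$ differ at most by a factor $2$. Also, every cube reached from $Q$ by at most $N$ steps between neighbours lies in $B(c_Q,\rho(c_Q))$.

On $(1-\frac12\eta_i)B_i$ we have $\frac12\eta_ir_i\le\rho\le\frac32\eta_ir_i$. It follows that if $4Q$ meets $(1-\eta_i)\overline{B_i}$, then
\begin{equation}\label{size}
\frac{\eta_ir_i}{6M}\le\ell(Q)\le\frac{2\eta_ir_i}{M},\qquad\diam4Q\le\frac{\eta_ir_i}{10}.
\end{equation}
Let $\T_0$ consist of the cubes of $\D$ which meet some $(1-3\eta_i)\overline{B_i}$. Finally, write $\lambda_Q=\diam f(Q)$.

\begin{prop}\label{Main}
Suppose that $f$ is smoothable. For every admissible family there is a diffeomorphism $g:\Omega\to\Delta$ such that
\begin{enumerate}[\upshape(1)]
\item $|f^{-1}(g(x))-x|\le\rho(x)/2$ for all $x\in\Omega$;
\item $g=A_i$ on each cube of $\T_0$ contained in $B_i$;
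\item for all $Q\in\D$ and $x\in Q$,
$$|Dg(x)|\le\Lambda\,\frac{\lambda_Q}{\ell(Q)},\qquad|(Dg(x))^{-1}|\le\Lambda\,\frac{\ell(Q)}{\lambda_Q},$$
where $\Lambda=\Lambda(d,K^*(x))$ depends only on $d$ and $K^*(x)$ and is nondecreasing in $K^*(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
\step{1}{Setup}
Colour $\D$ with the colours $1,\dots,N$ so that distinct neighbours have different colours. For $0\le j\le N$ let $\T_j$ be the union of $\T_0$ and the cubes of colour at most $j$, and put
$$t_j=2-\frac j{2N},\qquad C_j=\bigcup_{Q\in\T_j}t_jQ,\qquad G_j=\bigcup_{Q\in\T_j}\inte t_jQ .$$
For $h:\Omega\to\er^d$ and $Q\in\D$ define the normalized map
$$h^Q(x)=\lambda_Q^{-1}\big(h(c_Q+\ell(Q)x)-f(c_Q)\big),\qquad x\in U .$$
The \emph{pattern} $\pi(Q)$ records the neighbours of $Q$ in these coordinates, their colours, and which of them belong to $\T_0$. Here $Q$ counts as its own neighbour. There are finitely many patterns. The pattern determines the set $G_j^Q$, the part of $G_j$ contributed by the neighbours of $Q$, written in the same coordinates.

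Put $K_0(Q)=K(c_Q)$, and let $K_{j+1}(Q)$ be the maximum of $K_j$ over the neighbours of $Q$. Then $K_N(Q)\le K^*(x)$ for all $x\in Q$.

We construct homeomorphisms $h_j:\Omega\to\Delta$, $0\le j\le N$, such that
\begin{itemize}
\item[(a$_j$)] $h_j$ is smoothable rel $C_j$;
\item[(b$_j$)] for every $Q\in\D$, the map $h_j^Q$ belongs to a compact set $\K_j(K_j(Q),\pi(Q))$ in $\E(G_j^Q)$, which depends only on $d$, $j$, $K_j(Q)$ and $\pi(Q)$.
\end{itemize}
In particular these compact sets will not depend on $f$, on $\rho_0$ or on the balls.

\step{2}{The map $h_0$}
Define a homeomorphism $\Phi_0$ of $\Omega$ by
$$\Phi_0(x_i+r_iy)=x_i+r_i\,e_{n_i}(u_i)(y)\quad\text{for }|y|<1,$$
and as the identity outside the balls. Let $h_0=f\circ\Phi_0$. Then $h_0$ is isotopic to $f$, equals $A_i$ on $(1-2\eta_i)B_i$, and equals $f$ outside $\bigcup_i(1-\eta_i)B_i$. By \eqref{size} we have $C_0\subset\bigcup_i(1-\frac52\eta_i)\overline{B_i}$. So Lemma~\ref{Top}(b) gives (a$_0$).

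For (b$_0$), consider any sequence of maps $h_0^Q$, arising from any data, with a fixed pattern and a fixed value $K=K_0(Q)$. We must find a convergent subsequence. If $4Q$ misses every $(1-\eta_i)\overline{B_i}$, then $h_0^Q=f^Q$ and $G_0^Q\cap U=\emptyset$, and \eqref{qs} suffices.

Otherwise \eqref{size} holds for some $i$, and \eqref{qs} holds on $2B_i$. Put
$$n=n_i,\qquad u=u_i,\qquad v=u\circ e_n(u),\qquad z=\frac{c_Q-x_i}{r_i},\qquad s=\frac{\ell(Q)}{r_i}.$$
Then $\frac1{6Mn}\le s\le\frac2{Mn}$, and
$$f^Q(x)=b+T\,\frac{u(z+sx)-z}{s},\qquad h_0^Q(x)=b+T\,\frac{v(z+sx)-z}{s},$$
where $T=\ell(Q)Df(x_i)/\lambda_Q$ and $b=(A_i(c_Q)-f(c_Q))/\lambda_Q$.

By \eqref{qs}, $|T|\,|T^{-1}|\le\omega_K(1)$. The first fraction differs from $x$ by at most $\theta(n)/s\le\frac1{100}$. Since $f^Q(0)=0$ and $\diam f^Q(Q_0)=1$, we conclude that $T$, $T^{-1}$ and $b$ are bounded. So we may assume that they converge, and that one of the following two cases occurs.

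If $n$ is constant, we may also assume that $z$ and $s$ converge and, by \eqref{qs}, that $u$ converges to an embedding. Then so does $v$, by the continuity of $e_n$. If $n\to\infty$, then $|v-\id|/s\le12M/n\to0$, so $h_0^Q$ tends to an invertible affine map. In both cases $h_0^Q(x)=b+Tx$ on $G_0^Q\cap U$, so the convergence is smooth there. We let $\K_0(K,\pi)$ be the closure of the set of all maps $h_0^Q$ that can arise.

\step{3}{From $h_j$ to $h_{j+1}$}
Let $\D'$ be the set of cubes of colour $j+1$. The cubes $4Q$, $Q\in\D'$, are pairwise disjoint. Put
$$\widehat C=\bigcup_{Q\in\T_j}t_{j+1}Q\subset G_j,\qquad\widehat D=\bigcup_{Q\in\D'}t_{j+1}Q,\qquad\widehat V=\bigcup_{Q\in\D'}\inte3Q,$$
so that $\widehat C\cup\widehat D=C_{j+1}$. In the coordinates of each $Q\in\D'$ apply Lemma~\ref{Local} to $h_j^Q$ and the compact set in (b$_j$). Take $G=G_j^Q$, $D=t_{j+1}Q_0$, and let $C$ be the part of $\widehat C$ contributed by the neighbours of $Q$. The set $\K^*$ is fixed once and for all for each $j$, $K_j(Q)$ and $\pi(Q)$.

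The homeomorphisms given by the lemma combine into a homeomorphism $e$ of $\Omega$. By Lemma~\ref{Local}(1), the map $h_j\circ e$ is still smoothable rel $\widehat C$. Theorem~\ref{KS}(a) now gives a homeomorphism $\widetilde\phi$, equal to the identity near $\widehat C\cup(\Omega\setminus\widehat V)$, such that $h_j\circ e\circ\widetilde\phi$ is smoothable rel $C_{j+1}$.

In each $Q\in\D'$ the map $\widetilde\phi$ restricts to a solution for $(h_j\circ e)^Q$. Replace it there by the equivalent solution from Lemma~\ref{Local}(2), and call the resulting homeomorphism of $\Omega$ by the name $\phi$. Put
$$\Phi_{j+1}=e\circ\phi,\qquad h_{j+1}=h_j\circ\Phi_{j+1}.$$
For $d\ge5$ the concordances in the individual cubes are products near $C_{j+1}$ and near $\Omega\setminus\widehat V$. They therefore combine into a concordance rel $C_{j+1}$ between $\Sigma_{h_{j+1}}$ and $\Sigma_{h_j\circ e\circ\widetilde\phi}$. This proves (a$_{j+1}$), which for $d\le3$ is immediate.

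For (b$_{j+1}$), consider a sequence of maps $h_{j+1}^{Q'}$ with $\pi(Q')$ and $K_{j+1}(Q')$ fixed. Passing to a subsequence, we may assume that $\pi(Q)$ and $K_j(Q)$ are fixed for every neighbour $Q$ of $Q'$. We check relative compactness locally.

Near a point outside all the cubes $\frac72Q$, $Q\in\D'$, we have $h_{j+1}=h_j$ and $G_{j+1}\subset G_j$, so (b$_j$) applies. Any other point lies in $\inte4Q$ for a neighbour $Q\in\D'$. There $h_{j+1}^Q$ lies in a fixed compact set $\K^*\subset\E(G^*)$, and $G_{j+1}^Q\cap U\subset G^*$. The normalizations at $Q$ and $Q'$ differ by a fixed similarity in the domain and, by \eqref{qs}, by a similarity from a compact family in the target. So the sequence is relatively compact, and we define $\K_{j+1}$ as a closure, as in Step 2.

\step{4}{Conclusion}
Let $g=h_N$. Since $G_N=\Omega$, the homeomorphism $g:\Omega\to\Delta$ is a diffeomorphism. Since $Q_0\subset G_N^Q$, property (b$_N$) bounds $Dg^Q$ and its inverse on $Q_0$, which gives (3). The maps $\Phi_1,\dots,\Phi_N$ fix the cubes of $\T_0$ pointwise, which gives (2).

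Finally, $f^{-1}\circ g=\Phi_0\circ\Phi_1\circ\dots\circ\Phi_N$. For $j\ge1$ the map $\Phi_j$ moves a point $x$ only within a cube $4Q$ containing it, hence by at most $8\sqrt d\,\rho(x)/M$. The map $\Phi_0$ moves a point $x\in(1-\eta_i)B_i$ by at most $r_i/n_i^2\le\rho(x)/5$ and fixes all other points. As $\rho$ is $1$-Lipschitz, (1) follows from the choice of $M$.
\end{proof}

\subsection{Proof of Theorem~\ref{General}}
Clearly (i) implies (ii). By Lemma~\ref{Top}(a), condition (ii) implies that $f$ is smoothable, and so does (iii). If $f$ is smoothable, Theorem~\ref{KS}(a) with $D=\Omega$ gives (iii). It remains to derive (i) from smoothability.

\step{1}{An estimate independent of the balls}
Let $\bar p=\max\{p,d\}$ and $\bar q=\max\{q,d\}$. Then $Df\in L^{\bar p}_{\loc}$ and $Df^{-1}\in L^{\bar q}_{\loc}$. Let $g$ be any map given by Proposition~\ref{Main} and let $Q\in\D$. In this step the constants $c$ depend only on $d,p,q$ and $\inf_QK^*$.

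By \eqref{qs}, $|f(Q)|$ is comparable to $\lambda_Q^d$, and Proposition~\ref{Main}(3) gives $|g(Q)|\le c|f(Q)|$. By change of variables,
$$|f(Q)|\le\int_Q|Df|^d,\qquad|Q|\le\int_{f(Q)}|Df^{-1}|^d .$$
Using Jensen's inequality and $t^p\le1+t^{\bar p}$, we obtain
$$\Big(\frac{\lambda_Q}{\ell(Q)}\Big)^p\le\frac c{|Q|}\int_Q(1+|Df|^{\bar p}),\qquad
\Big(\frac{\ell(Q)}{\lambda_Q}\Big)^q\le\frac c{|f(Q)|}\int_{f(Q)}(1+|Df^{-1}|^{\bar q}).$$
So there is a continuous function $W\ge1$ on $\Omega$, depending only on $f,p,q$, such that the measure
$$\nu(S)=\int_SW\,(1+|Df|^{\bar p})+\int_{f(S)}(W\circ f^{-1})\,(1+|Df^{-1}|^{\bar q})$$
satisfies
\begin{equation}\label{cube}
\int_Q|Dg|^p+\int_{g(Q)}|Dg^{-1}|^q\le\nu(Q)\qquad\text{for all }Q\in\D .
\end{equation}
The measure $\nu$ is locally finite and absolutely continuous. It does not depend on $\rho_0$ or on the balls.

\step{2}{Choice of the balls}
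Let $\tau>0$. Choose $\rho_0\le\tau$ so small that $f$ oscillates by at most $\tau$ on each ball $B(x,\rho_0(x))$. Let $O_1,O_2,\dots$ be the interiors of the cubes of a Whitney decomposition of $\Omega$. For a ball $B_i$ with affine map $A_i$ write
$$\gamma_i=\int_{B_i}|Df-DA_i|^p+\int_{A_i(B_i)}|Df^{-1}-DA_i^{-1}|^q .$$
At almost every $x$ the map $f$ is differentiable with invertible derivative, $x$ is an $L^p$-Lebesgue point of $Df$, and $f(x)$ is an $L^q$-Lebesgue point of $Df^{-1}$ with value $(Df(x))^{-1}$. For any fixed $n$, all sufficiently small balls centred at such a point meet the admissibility conditions, and $\gamma_i/|B_i|$ tends to zero with the radius.

In each $O_k$ first fix a large $n$. Then use Vitali's theorem to choose finitely many such balls, with $n_i=n$ and disjoint closures in $O_k$, covering nearly all of $O_k$. By the absolute continuity of $\nu$ we can arrange that the set
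$$F=\Omega\setminus\bigcup_i(1-4\eta_i)B_i$$
satisfies
\begin{equation}\label{budget}
\nu(F\cap O_k)+\sum_{B_i\subset O_k}\gamma_i\le2^{-k}\tau\qquad\text{for every }k .
\end{equation}
Let $g$ be the diffeomorphism given by Proposition~\ref{Main} for this family.

\step{3}{The error}
By Proposition~\ref{Main}(1), both $\|g-f\|_{L^\infty}$ and $\|g^{-1}-f^{-1}\|_{L^\infty}$ are at most $\tau$.

Let $E$ be the union of the cubes not in $\T_0$. Then $E\subset F$, and we claim that $g(E)\subset f(F)$. Indeed, suppose that $x'=f^{-1}(g(x))$ lies in $(1-4\eta_i)B_i$. Proposition~\ref{Main}(1) gives $\rho(x)\le2\rho(x')\le2\eta_ir_i$, and hence $|x-x'|\le\eta_ir_i$. So $x\in(1-3\eta_i)B_i$ and $x\notin E$.

Summing \eqref{cube} over the cubes in $E$, we get
$$\int_E|Dg-Df|^p+\int_{g(E)}|Dg^{-1}-Df^{-1}|^q\le2^{p+q+1}\nu(F)\le2^{p+q+1}\tau .$$
The set $\Omega\setminus E$ lies in $\bigcup_iB_i$, and $g=A_i$ on its part in $B_i$. So the same integrals over $\Omega\setminus E$ and $g(\Omega\setminus E)$ add up to at most $\sum_i\gamma_i\le\tau$. For small $\tau$ this is \eqref{approx}.

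\step{4}{The remaining assertions}
If $f$ is $K$-quasiconformal, then $K^*\le K+1$. So Proposition~\ref{Main}(3) holds with $\Lambda=\Lambda(d,K+1)$, and $g$ is $\Lambda^2$-quasiconformal. If $|Df|,|Df^{-1}|\le L$, we may take $K=L^2$. The ratio $\lambda_Q/\ell(Q)$ is then bounded above and below in terms of $d$ and $L$, and so are $|Dg|$ and $|Dg^{-1}|$.

For $d\le3$ every homeomorphism is smoothable by definition. For $d\geq5$, the map $f$ is smoothable whenever all the groups $H^k(\Omega;\pi_k(\TO))$ vanish. This is so if $\Omega$ is contractible. Since $H^k(\Omega)=0$ for $k\ge d$ with any coefficients, it is also so if $d\le7$ and $H^3(\Omega;\zet/2)=0$.
\qed

\begin{remark}
Suppose that $f$ is locally bi-Lipschitz and smoothable. Then the $L^p$ and $L^q$ norms in \eqref{approx} can be replaced by rearrangement invariant norms $X$ and $Y$ whose fundamental functions tend to zero at the origin, as in \cite[Theorem B]{CDV}. Indeed, Proposition~\ref{Main} bounds $|Dg-Df|$ on $O_k$, and $|Dg^{-1}-Df^{-1}|$ on $f(O_k)$, by a constant $c_k$ independent of the balls. Take $p=q=1$. The integrals of these two errors over $O_k$ and $f(O_k)$ are then at most $c_k+1$ times the left side of \eqref{budget}, which we can make as small as we like for each $k$ separately. Hence their $X$ and $Y$ norms on these sets can be made smaller than $2^{-k}\epsilon$, and we sum over $k$.
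\end{remark}

\section{The obstruction in higher dimensions}\label{Higher}

We use the following facts from \cite{HM}. A smoothing of a piecewise linear (PL) manifold $P$ is a smooth structure compatible with its triangulation. If one smoothing is fixed, the concordance classes of smoothings correspond naturally to the homotopy classes of maps $P\to\PO$. Concordant smoothings are diffeomorphic, and every smoothing of $P\times\er$ is concordant to a product. The groups $\Gamma_k=\pi_k(\PO)$ are finite and vanish for $k\le6$, and $\Gamma_7\cong\zet/28$ is the group of homotopy $7$-spheres \cite{Cerf,KM}.

\subsection{Proof of Theorem~\ref{PL}}
The case $d=4$ is \cite[Theorem A]{CDV}. The map $f$ is locally bi-Lipschitz, so in the other dimensions Theorem~\ref{General} applies, and we need only show that $f$ is smoothable when $d\ge5$. The structure $\Sigma_f$ is a smoothing of the PL manifold $\Omega$. The obstructions to a concordance with the standard smoothing lie in $H^k(\Omega;\Gamma_k)$, $k\ge7$. These groups vanish in cases (a) and (c).

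In case (b) there is a single obstruction $o\in H^7(\Omega;\Gamma_7)$. By Alexander duality, $H_6(\Omega;\zet)\cong\check H^1(S^8\setminus\Omega;\zet)$, which is torsion free. Hence $\operatorname{Ext}(H_6(\Omega;\zet),\Gamma_7)=0$, and $o$ is determined by its values on $H_7(\Omega;\zet)$. This group is generated by the boundary components of compact $8$-dimensional PL submanifolds of $\Omega$. Let $P$ be such a component. We must show that $o[P]=0$.

Let $W_1\subset S^8$ be the closure of one side of $P$, and let $W_2\subset S^8$ be the closure of the side of $f(P)$ which corresponds to the other side of $P$. Then $X=W_1\cup_fW_2$ is a closed oriented PL manifold. It is covered by two open subsets of $S^8$, with transition map $f$ on a bicollar of $P$. The two smoothings of the bicollar differ by $o[P]$. They can therefore be matched away from a point, and $X$ minus an open ball has a smoothing whose boundary is the homotopy sphere $\pm o[P]\in\Gamma_7$.

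Since $H^1(\Omega;\zet/2)=0$, the spin structure of $\Omega$ is unique and is preserved by $f$. Thus $X$ is spin. The intersection forms of $W_1$ and $W_2$ vanish, so the signature $\sigma(X)$ is zero by additivity. The rational class $p_1(X)$ vanishes on $W_1$ and on $W_2$, so $p_1(X)^2=0$. The Eells--Kuiper invariant of the boundary sphere is therefore
$$\frac{p_1(X)^2[X]-4\sigma(X)}{896}=0\in\mathbb Q/\zet .$$
This invariant is injective on $\Gamma_7$ \cite{EeK}, so $o[P]=0$.
\qed

\medskip
The hypothesis in (b) was used only to know that $f$ preserves the spin structure. We do not know whether $o$ can be nonzero when it does not.

\subsection{Proof of Theorem~\ref{Counter}}
(a) By \cite{Brieskorn}, the link
$$\Sigma=\{z\in\mathbb C^5:\ z_1^5+z_2^3+z_3^2+z_4^2+z_5^2=0,\ |z|=1\}\subset S^9$$
is a homotopy $7$-sphere not diffeomorphic to $S^7$, and its normal bundle is trivial. Put $k=d-8\ge1$, and let $\mathbb T^k$ be the $k$-torus. Since $\mathbb T^k\times\er$ embeds in $\er^{k+1}$, there are domains $\Omega',\Delta'\subset\er^d$ diffeomorphic to $S^7\times\mathbb T^k\times\er$ and to $\Sigma\times\mathbb T^k\times\er$ respectively.

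These domains are not diffeomorphic. Otherwise $S^7\times\mathbb T^k$ and $\Sigma\times\mathbb T^k$ would be $h$-cobordant. The Whitehead group of $\zet^k$ vanishes \cite{BHS}, so by the $s$-cobordism theorem they would be diffeomorphic. After composing with a linear automorphism of the torus, we may assume that the diffeomorphism induces the identity on $\pi_1$. It then lifts to a diffeomorphism of $S^7\times\mathbb T^{k-1}\times\er$ onto $\Sigma\times\mathbb T^{k-1}\times\er$. Repeating the argument, we arrive at a diffeomorphism of $S^7$ onto $\Sigma$, a contradiction.

On the other hand, $\Sigma$ is PL homeomorphic to $S^7$ by Smale's theorem. Let $P$ be the PL manifold $S^7\times\mathbb T^k$. By the uniqueness of smooth triangulations there are PL homeomorphisms $\alpha:P\times\er\to\Omega'$ and $\beta:P\times\er\to\Delta'$. Put
$$\Omega=\alpha(P\times(0,1)),\qquad\Delta=\beta(P\times(0,1)),\qquad f=\beta\circ\alpha^{-1}|_\Omega .$$
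The map $f$ extends to a PL homeomorphism of compact polyhedra, so it is bi-Lipschitz. The smoothing of $P\times\er$ induced by $\alpha$ is concordant to a product, so $\Omega$ is diffeomorphic to $\Omega'$. Likewise $\Delta$ is diffeomorphic to $\Delta'$. This proves (a).

(b) Lashof \cite{Lashof} constructed a locally flat knot $S^3\subset S^5$ which no homeomorphism of $S^5$ carries to a smooth knot. It has a normal bundle \cite{KS2}, necessarily trivial. So it is the image of $S^3\times\{0\}$ under an embedding $f_0:S^3\times\er^2\to\er^5$, where we identify $S^3\times\er^2$ smoothly with a domain in $\er^5$.

The map $f_0$ is not smoothable. If it were, Theorem~\ref{KS}(a) would give a compactly supported $\phi$ such that $f_0\circ\phi$ is a local diffeomorphism near $S^3\times\{0\}$. Then $f_0\circ\phi\circ f_0^{-1}$, extended by the identity, would carry the knot to a smooth one. By Theorem~\ref{KS}(b), the map $f_1=f_0\times\id$ on $S^3\times\er^{d-3}$ is not smoothable either.

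By Sullivan's theorem \cite{Sullivan,TV}, $f_1$ is a locally uniform limit of locally bi-Lipschitz embeddings. If all of them were smoothable, Theorem~\ref{General} would make $f_1$ a locally uniform limit of smooth embeddings, contrary to Lemma~\ref{Top}(a). Choose one that is not smoothable, and let $f$ be its restriction to $S^3\times B^{d-3}$, where $B^{d-3}$ is the open unit ball. Then $f$ is bi-Lipschitz. It is not smoothable, because the inclusion of its domain in $S^3\times\er^{d-3}$ is a homotopy equivalence. So it is not isotopic to a diffeomorphism.

In both cases Theorem~\ref{General} shows that $f$ is not a locally uniform limit of smooth embeddings. Suppose finally that smooth embeddings $g_n$ converge to $f$ in $W^{1,p}_{\loc}$ with $p>d-1$. By Fubini's theorem and Morrey's inequality, a subsequence converges uniformly on almost every small sphere about each point of a countable dense set. Each coordinate of an embedding attains its extrema over a closed ball on the boundary sphere. Since $f$ is continuous, the subsequence converges locally uniformly, a contradiction.
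\qed

\end{document}
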